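\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Diophantine tori and eigenvalue asymptotics for non-selfadjoint operators in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\te}{\widetilde{\epsilon}}
\newcommand{\real}{{\bf R}}
\newcommand{\z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\tR}{\widetilde{R}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theo}{Theorem}[section]
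\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newenvironment{proof}{\vspace{.2cm}\noindent{\em Proof:}}{\hfill$\Box$\vspace{.2cm}}
\newcommand{\Remark}{\vskip 2mm\noindent{\em Remark}. }

\begin{document}
\maketitle

\begin{abstract}
We consider the damped wave equation, and small non-selfadjoint perturbations of semiclassical Schr\"odinger operators, on a closed manifold of any dimension. For almost every damping, all the complex numbers that the Bohr--Sommerfeld rule attaches to a compact family of Diophantine invariant tori are true eigenvalues modulo $\cO(h^\infty)$, with multiplicities. Nothing is assumed about the flow away from the tori, and the coefficients need only be smooth. For non-degenerate completely integrable geodesic flows, this gives complete asymptotic expansions for a set of eigenfrequencies of density one. For analytic operators on $\T^n$ we also treat perturbations of strength $h^\delta$, after an exponentially small random change of the damping.
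\end{abstract}

\section{Introduction and statement of main results}

An invariant Lagrangian torus with Diophantine frequencies carries quasimodes, and for a selfadjoint operator the spectral theorem converts them into eigenvalues~\cite{La,CdV,Po}. This works in every dimension, whatever the flow does elsewhere. For non-selfadjoint operators the conversion fails in general, because the resolvent may be very large far from the spectrum~\cite{DSZ}.

Building on the work of Melin and Sj\"ostrand~\cite{MeSj}, Hitrik, Sj\"ostrand and V\~u Ng\d{o}c~\cite{HSV} overcame this difficulty for analytic operators $P+i\eps Q$ in dimension two. They use Diophantine tori as walls in the three-dimensional energy surface. Their global hypothesis is that the long time averages of the perturbation lie above its mean over the tori on one side of the walls, and below it on the other. This yields a weight making the operator elliptic away from the tori, and all eigenvalues in a spectral window are then given by a Bohr--Sommerfeld rule. The later works~\cite{HS08,HS12,HS18} allow for rational tori, count the eigenvalues between two Diophantine levels, and describe the edge of the spectral band. All of them require analyticity and dimension two.

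In dimension $n\geq 3$ a torus does not separate the energy surface. Even when the flow is integrable, the tori with a given energy and a given mean of the perturbation form an $(n-2)$-dimensional family, which typically contains resonant tori. The general results available there concern the number of eigenvalues~\cite{Sj00,An}. Quasimodes can be constructed, see for instance~\cite{Ar}, but the maximum principle arguments that lead from quasimodes to complex eigenvalues~\cite{TZ,Hi} operate only very close to the real axis. We know of no result showing that the quasi-eigenvalues of KAM tori in the interior of the band are eigenvalues when $n\geq 3$. The purpose of this paper is to prove that they are, for almost every damping, in every dimension, with no global hypothesis and no analyticity.

\medskip
Let $M$ be a closed connected smooth Riemannian manifold of dimension $n\geq2$. Let $P=-h^2\Delta+V$ with $V\in C^\infty(M;\real)$, and put $p=|\xi|^2+V$. Given a real function $a$ on $M$, the damping, we consider
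\begin{equation}\label{pencil}
\cP(z)=P+i\eps b(z)a-z:\ H^2(M)\to L^2(M),\qquad R(z)=\cP(z)^{-1},
\end{equation}
in two cases.
\begin{itemize}
\item[(S)] $b=1$. This is the spectral problem for $P_\eps=P+i\eps a$.
\item[(W)] $V=0$, $\eps=h$, $b(z)=2\sqrt z$, $\Re z>0$. With $\tau=\sqrt z/h$, this is the eigenfrequency problem $(-\Delta+2i\tau a-\tau^2)u=0$ for the damped wave equation $(\partial_t^2-\Delta+2a\partial_t)v=0$.
\end{itemize}
The eigenvalues are the points where $\cP(z)$ is not invertible. They are always repeated according to algebraic multiplicity.

A {\em KAM chart} consists of an open ball $B\subset\real^n$, a compact set $E\subset B$, a real function $p_\infty\in C^\infty(B)$, and a smooth symplectic embedding $\kappa:\T^n_\varphi\times B_I\to T^*M$ with $\kappa^*(\xi\,dx)-I\,d\varphi$ exact, such that
\begin{equation}\label{flat}
p\circ\kappa(\varphi,I)-p_\infty(I)\ \hbox{ vanishes to infinite order on }\T^n\times E,
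\end{equation}
\begin{equation}\label{dio}
|\omega(I)\cdot m|\geq \frac1{C_0|m|^{N_0}},\qquad I\in E,\quad 0\neq m\in\z^n,\quad \omega=\nabla p_\infty .
\end{equation}
Here $\T^n=\real^n/2\pi\z^n$. By the Birkhoff normal form, a single smooth invariant Diophantine Lagrangian torus has such a chart, with $E$ a point. The KAM theorem provides charts with $E$ of positive measure~\cite{La,Pos,Po}.

A {\em system of charts} is a finite family of KAM charts with disjoint images. We shall write as if there were only one chart. In general each index $k$ below carries the label of its chart, and indices from different charts are at infinite distance from each other.

Fix $0<\delta\leq 1/20$, as small as we wish. Let $\vartheta\in\z^n$ be the Maslov class of the tori, and put
$$
I_k=h(k+\vartheta/4),\qquad \cI(r)=\{k\in\z^n;\ \dist(I_k,E)\leq rh^\delta\}.
$$
In section 3 we construct the quantum Birkhoff normal form
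\begin{equation}\label{qbnf}
P^{(\infty)}(I,\zeta;h)\sim p_\infty(I)+ih\zeta\langle a\rangle(I)+\sum_{j\geq2}h^jd_j(I,\zeta),
\end{equation}
where $\langle a\rangle(I)$ is the mean of $a$ over $\kappa(\T^n\times\{I\})$ and $d_j$ is a polynomial in $\zeta$. When $\eps\leq h$, the {\em quasi-eigenvalue} $z_k$ is the solution near $p_\infty(I_k)$ of
\begin{equation}\label{zk}
z=P^{(\infty)}(I_k,\eps b(z)/h;h).
\end{equation}
In case (W) it corresponds to the quasi-eigenfrequency
\begin{equation}\label{tauk}
\tau_k=h^{-1}\sqrt{z_k}=h^{-1}\sqrt{p_\infty(I_k)}+i\langle a\rangle(I_k)+\cO(h).
\end{equation}
We say that the Bohr--Sommerfeld rule holds to order $N$ if
\begin{itemize}
\item[$({\rm BS}_N)$] there is an injective map $k\mapsto z(k)$ from $\cI(1)$ into the list of eigenvalues such that $|z(k)-z_k|\leq h^N$ for every $k\in\cI(1)$.
\end{itemize}
Here $z_k$ may be computed from any truncation of its series with an error $\cO(h^{N+1})$, so that only finitely many derivatives of $a$ are involved.

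Let $\phi_j$ be a real orthonormal basis of eigenfunctions of $(1-\Delta)^{1/2}$, with eigenvalues $\lambda_j\geq1$. Our dampings will be
\begin{equation}\label{rand}
a=a_0+\sum_j\sigma_j\alpha_j\phi_j ,
\end{equation}
where $a_0$ is real and the $\alpha_j$ are independent and uniformly distributed in $[-1,1]$. In the first three theorems $a$ does not depend on $h$, and
\begin{equation}\label{sig}
\sigma_j=c_0\lambda_j^{-s(\lambda_j)},\qquad s\geq0\hbox{ non-decreasing},\quad s(\lambda^2)\leq s(\lambda)+1 .
\end{equation}
The constant $c_0>0$ is arbitrary, so we can keep $a>0$ if $a_0>0$. When $a_0\in C^\infty$ and $s(\lambda)\to\infty$, all the functions (\ref{rand}) lie in a bounded subset of $C^\infty(M)$. Functions $s$ as in (\ref{sig}) can tend to infinity arbitrarily slowly.

\begin{theo}\label{main}
Fix a system of charts and $a_0\in C^\infty(M;\real)$. There is a function $s_*(\lambda)\to\infty$ such that the following holds whenever $s$ satisfies {\rm(\ref{sig})}, $s(\lambda)\to\infty$, and $s(\lambda)\leq s_*(\lambda)$ for large $\lambda$.
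\begin{enumerate}
\item In case {\rm(W)}, almost surely, for every $N$ the property $({\rm BS}_N)$ holds for all sufficiently small $h$.
\item In case {\rm(S)}, let $N,K\geq1$. If $h$ is small enough and $h^K\leq\eps\leq h$, then $({\rm BS}_N)$ holds with probability at least $1-h^N$.
\end{enumerate}
\end{theo}

The probability measure above is adapted to $a_0$ and to the charts. In finite regularity a single measure serves for all of them.

\begin{theo}\label{prev}
Given $N$, $N_0$ and $\delta$, let $\ell$ be a sufficiently large integer, and take $s(\lambda)=\ell+2n$. For every $a_0\in C^\ell(M;\real)$, almost surely, $({\rm BS}_N)$ holds in case {\rm(W)} for every system of charts with exponent $N_0$ and all $h$ small enough, depending on the system. Thus the dampings with this property are prevalent in $C^\ell(M;\real)$, in the sense of {\rm\cite{HSY}}.
\end{theo}

The set $\cI(1)$ has $(2\pi h)^{-n}(\vol\kappa(\T^n\times E)+o(1))$ elements. Hence KAM tori account for their full Weyl share of the eigenvalues, each one being known to all orders. In the integrable case this is almost the whole spectrum.

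\begin{theo}\label{integ}
Consider case {\rm(W)}. Assume that for some $N_0$, almost every point of $T^*M$ lies in an action-angle chart for $p$, on a torus satisfying {\rm(\ref{dio})} with some $C_0$. Let $a_0\in C^\infty(M;\real)$, and let $s$ as in {\rm(\ref{sig})} tend to infinity slowly enough. Then almost surely, for every $\theta>0$ there is a system of charts with the following property. For every $N$ and all large $\lambda$, a proportion at least $1-\theta$ of the eigenfrequencies with $\lambda\leq\Re\tau\leq2\lambda$ are matched one-to-one, within $\lambda^{-N}$, with the numbers {\rm(\ref{tauk})} for $h=1/\lambda$, $k\in\cI(1)$.
\end{theo}

The hypothesis holds, with $N_0>n-1$, for every completely integrable geodesic flow whose frequency map is non-degenerate almost everywhere.

Our last result reaches the whole range of $\eps$ in Theorem 1.1 of~\cite{HSV}. Let $M=\T^n$, with an arbitrary analytic metric and analytic $V$, $a_0$. Let $\Lambda\subset p^{-1}(E_0)$ be the graph of an analytic closed one-form. Assume that $M$ has analytic angular coordinates $\varphi$ in which the flow on $\Lambda$ is $\dot\varphi=\omega$, with $\omega$ Diophantine. Write the one-form as $I_0\cdot d\varphi+dS$, and put
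$$
\eta_k=hk-I_0,\qquad \cI(r)=\{k\in\z^n;\ |\eta_k|\leq rh^\delta\}.
$$
The quasi-eigenvalues are now $z_k\sim d(\eta_k,\eps,h)$, where
$$
d(\eta,\eps,h)=E_0+\omega\cdot\eta+i\eps\langle a_0\rangle_\Lambda+\ldots
$$
is the formal power series given by the normal form of $P+i\eps a_0$; see section 6.

\begin{theo}\label{anal}
In this situation, consider case {\rm(S)} with $h^K\leq\eps\leq h^{2\delta}$. In {\rm(\ref{rand})} take $\sigma_j=\exp(-h^{3\delta/2-1})$ for $\lambda_j\leq h^{-6/5}$ and $\sigma_j=0$ otherwise. Then for every $N$ and all sufficiently small $h$, the property $({\rm BS}_N)$ holds with probability at least $1-h^N$.
\end{theo}

\Remark These theorems do not contain those of~\cite{HSV}, which apply to every perturbation satisfying the global hypothesis and exclude other eigenvalues from the window. Without that hypothesis the rest of the phase space may contribute eigenvalues, and we do not describe them. We make no claim about the exceptional dampings or about the eigenfunctions.

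\medskip
The proofs compare two small quantities. Write $\sigma(\lambda)=\lambda^{-s(\lambda)}$. The random coefficients at frequencies up to $h^{-6/5}$ force the resolvent to be at most $1/\sigma(h^{-6/5})$, up to powers of $h$ and of the distance to the spectrum. On the other hand, we can solve $\cP(z)u=f$ near the tori with an error $\sigma(h^{-4/5})$. This error is too large to be absorbed by the resolvent bound. But if the adjoint equation is solved as well, the error enters the matrix elements of the resolvent {\em squared}, and $2\cdot\frac45>\frac65$. The true resolvent, localized near the tori, is therefore that of the normal form.

Random perturbations of non-selfadjoint operators have been studied by Hager and Sj\"ostrand~\cite{HaSj}, and in the multiplicative case by Sj\"ostrand~\cite{Sj10}; see also~\cite{BMS,Be}. There the randomness destroys Bohr--Sommerfeld spectra and produces a Weyl law. Here it is what makes the rule valid. We borrow from~\cite{Sj10} the use of the symmetry $\cP^t=\cP$, and our way of exploiting it was suggested by the bound on permuted Lagrangian graph bases in~\cite{MP}. Averaged resolvent bounds, fractional moments and two-sided resolvent expansions are familiar from the theory of Anderson localization~\cite{We,AM,FS}. In the selfadjoint KAM setting, generic parameters were used by Gomes and Hassell~\cite{GH} to relate quasimodes to eigenfunctions.

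The paper is organized as follows. Section 2 contains the resolvent estimate, and section 3 the normal form. In section 4 we compute the resolvent near the tori. Theorems \ref{main} and \ref{prev} are proved in section 5, Theorem \ref{anal} in section 6, and Theorem \ref{integ} in section 7.

\section{A resolvent estimate for random dampings}

This section involves no dynamics. We fix bounded open rectangles $\Omega\Subset\widetilde\Omega\subset{\bf C}$, with $\widetilde\Omega\Subset\{\Re z>0\}$ in case (W). We shall use Weyl's law for the $\lambda_j$ and the bounds $\|\phi_j\|_{C^r}\leq C_r\lambda_j^{r+n/2}$. Put
$$
\widetilde\mu=h^{-6/5},\qquad \sigma_*=\min\{\sigma_j;\ \lambda_j\leq\widetilde\mu\},\qquad s_0=31n+10 .
$$

\begin{prop}\label{weg}
Let $a$ be given by {\rm(\ref{rand})}, where the $\sigma_j\geq0$ may depend on $h$, $\sigma_*>0$, and $\|a_0\|_{C^{s_0}}+\sum\sigma_j\|\phi_j\|_{C^{s_0}}=\cO(1)$. For $h,\eps>0$ small enough, there are $\cO(h^{-n})$ eigenvalues in $\Omega$, and
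\begin{equation}\label{moment}
{\bf E}\int_\Omega\|R(z)\|^{1/2}L(dz)\leq Ch^{-6n}(\eps\sigma_*)^{-1/2}.
\end{equation}
Here $L(dz)$ is the Lebesgue measure.
\end{prop}

\begin{proof}
{\em Reduction to a determinant.} Let $\Pi=1_{[0,C_1]}(-h^2\Delta)$, which has rank $\cO(h^{-n})$. Choose $C_1$ so large that $\Re(\cP(z)+C_1\Pi)\geq1$ for $z\in\widetilde\Omega$ and all complex $a$ with $\|\eps ba\|_\infty\leq1$. Then $\tR=(\cP+C_1\Pi)^{-1}$ has norm at most $1$. On the range of $\Pi$ put
$$
{\cal M}=1-C_1\Pi\tR\Pi,\qquad \cD(z,a)=\det{\cal M}.
$$
The function $\cD$ is holomorphic in $z$ and $a$, and $\log|\cD|\leq Ch^{-n}$. Its zeros in $z$ are the eigenvalues, with their multiplicities; see~\cite{Sj00} or section 2 of~\cite{An}. Away from them the resolvent identity gives
\begin{equation}\label{F}
R=\tR+F,\qquad F=C_1\tR\Pi{\cal M}^{-1}\Pi\tR,\qquad {\cal M}^{-1}=1+C_1\Pi R\Pi .
\end{equation}
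Fix a non-real point $z_*\in\widetilde\Omega$. For small $\eps$ we have $R(z_*)=\cO(1)$, so $\log|\cD(z_*,a)|\geq-Ch^{-n}$. The subharmonic functions $h^n\log|\cD(\cdot,a)|$ are thus bounded above, and bounded below at one point. Hence they are bounded in $L^1_{\rm loc}(\widetilde\Omega)$ (\cite{Ho}, Theorem 4.1.9), and their Laplacians have locally bounded mass. This bounds the number of eigenvalues, and shows that for every $a$ of the form (\ref{rand}),
\begin{equation}\label{L1}
\int_\Omega\bigl|\log|\cD(z,a)|\bigr|\,L(dz)\leq Ch^{-n}.
\end{equation}

{\em The Hessian of $\log\cD$ controls the resolvent.} Put $\beta=i\eps b(z)$. The derivative of $\log\cD$ with respect to $a$ in the direction $\phi$ is $\beta\tr(F\phi)$. The derivative of $F$ in the direction $\psi$ is $-\beta(R\psi R-\tR\psi\tR)$. The Hessian of $\log\cD$ is therefore
\begin{equation}\label{hess}
H(\phi,\psi)=-\beta^2\bigl(\tr(F\psi F\phi)+\tr(F\psi\tR\phi)+\tr(\tR\psi F\phi)\bigr).
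\end{equation}
Both $\cP$ and $\Pi$ equal their transposes, so the kernel of $F$ is symmetric, and
\begin{equation}\label{square}
\tr(F\psi F\phi)=\iint F(x,y)^2\phi(x)\psi(y)\,dx\,dy .
\end{equation}

Suppose that $\|F\|\geq1$. By (\ref{F}), $F(x,y)=\sum c_{ij}v_i(x)v_j(y)$, where the sum has $\cO(h^{-2n})$ terms, $c_{ij}=\cO(\|F\|)$, and $v_i=\tR\phi_i$ with $\phi_i$ in the range of $\Pi$. The equation
$$
-h^2\Delta v_i=\phi_i-C_1\Pi v_i-(V+\beta a-z)v_i
$$
shows that $v_i$ is bounded in the semiclassical Sobolev space of order $s_0$. Hence $(h\partial)^\nu v_i=\cO(h^{-n/2})$ in $L^\infty$ for $|\nu|\leq30n+10$. For derivatives on $M\times M$ up to the same order we get
$$
(h\partial)^\nu\bigl(F(x,y)^2\bigr)=\cO(h^{-6n}\|F\|^2).
$$

Expand the function $F(x,y)^2$ in the basis $\phi_j(x)\phi_l(y)$. The terms with $\max(\lambda_j,\lambda_l)>\widetilde\mu$ have total $L^2$ norm at most
$$
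C(h\widetilde\mu)^{-30n-10}h^{-6n}\|F\|^2=Ch^2\|F\|^2 .
$$
The $L^1$ norm of $F(x,y)^2$ is $\|F\|_{\rm HS}^2\geq\|F\|^2$, so its $L^2$ norm is at least $\|F\|^2/C$. By (\ref{square}), there are therefore $j,l$ with $\lambda_j,\lambda_l\leq\widetilde\mu$ such that
$$
|\tr(F\phi_lF\phi_j)|\geq C^{-1}\widetilde\mu^{-n}\|F\|^2 .
$$
For these directions the other two traces in (\ref{hess}) are $\cO(h^{-n}\widetilde\mu^n\|F\|)$. It follows, whatever the size of $F$, that
$$
\|R(z)\|\leq Ch^{-4n}\Bigl(1+\eps^{-1}\max_{\lambda_j,\lambda_l\leq\widetilde\mu}|H(\phi_j,\phi_l)|^{1/2}\Bigr).
$$
Let $\Psi$ consist of the functions $\sigma_j\phi_j$ and $\sigma_j\phi_j+\sigma_l\phi_l$, where $j\neq l$ and $\lambda_j,\lambda_l\leq\widetilde\mu$. It has $\cO(h^{-3n})$ elements. By polarization,
\begin{equation}\label{polar}
\|R(z)\|^{1/2}\leq Ch^{-2n}\Bigl(1+(\eps\sigma_*)^{-1/2}\sum_{\psi\in\Psi}|H(\psi,\psi)|^{1/4}\Bigr).
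\end{equation}

{\em Averaging.} Let $f$ be holomorphic for $|t|<8$, with $|f|\leq e^Y|f(0)|\neq0$. By Jensen's formula it has $\cO(Y)$ zeros $t_i$ in $|t|\leq4$. Dividing them out and using the Borel--Carath\'eodory inequality, we get $f'/f=\sum(t-t_i)^{-1}+\cO(Y)$ for $|t|\leq2$. Cauchy's inequality then gives $|(\log f)''|\leq\sum|t-t_i|^{-2}+CY$ for $|t|\leq1$. Consequently
\begin{equation}\label{onevar}
\int_{-1}^1|(\log f)''(t)|^{1/4}dt\leq C(1+Y).
\end{equation}

For $\psi=\sigma_j\phi_j$ put $t=\alpha_j$. For $\psi=\sigma_j\phi_j+\sigma_l\phi_l$ write $(\alpha_j,\alpha_l)=(t+u,t-u)$, so that $(t,u)$ has a bounded density on $[-1,1]^2$. In both cases $a=a'+t\psi$, where $a'$ is of the form (\ref{rand}) and is determined by the variables other than $t$. Apply (\ref{onevar}) to $f(t)=\cD(z,a'+t\psi)$, with $Y=Ch^{-n}+|\log|\cD(z,a')||$. Integrate first in $z$, using (\ref{L1}), and then in the other variables. This gives
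$$
{\bf E}\int_\Omega|H(\psi,\psi)|^{1/4}L(dz)\leq Ch^{-n},
$$
and (\ref{moment}) follows from (\ref{polar}).
\end{proof}

The function $\|R(z)\|^{1/2}$ is subharmonic away from the set $\Sigma$ of eigenvalues. Markov's inequality and the sub-mean value property now show that for small $h$, with probability at least $1-h^N$,
\begin{equation}\label{res}
\|R(z)\|\leq\frac{h^{-12n-2N-2}}{\eps\sigma_*\,\dist(z,\Sigma\cup\partial\Omega)^4}\qquad\hbox{for all }z\in\Omega .
\end{equation}

\begin{lemma}\label{as}
In case {\rm(W)}, with $\sigma_j>0$ independent of $h$, almost surely {\rm(\ref{res})} holds with $N=2$, for every $\Omega$ and all sufficiently small $h$.
\end{lemma}

\begin{proof}
Fix a rectangle $\Omega_0$. By the Borel--Cantelli lemma, almost surely, for all small $h_0\in2^{-{\bf N}}$ the integral over $\Omega_0$ in (\ref{moment}) is at most $h_0^{-6n-2}(h_0\sigma_*)^{-1/2}$. Indicating the value of $h$ by a subscript, we have $\cP_h(z)=(h/h_0)^2\cP_{h_0}((h_0/h)^2z)$. Up to a constant factor, the same bound therefore holds over $\Omega$ for $h_0/2\leq h\leq h_0$, provided that $\Omega_0\supset[1,4]\cdot\Omega$. It remains to exhaust the right half-plane by countably many $\Omega_0$.
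\end{proof}

\section{The normal form construction}

In sections 3 and 4 we fix a system of charts, assume that $\eps\leq h$, and take $\Omega\supset p_\infty(E)$. The parameter $\zeta=\eps b(z)/h$ is then bounded. Put
$$
\mu=h^{-4/5},\qquad L=h^{-9/10},\qquad J=[h^{-1/30}].
$$
Since $\delta\leq1/20$, we have
\begin{equation}\label{room}
hJL\leq h^{1/15}\ll h^\delta .
\end{equation}

Let $e_k=(2\pi)^{-n/2}e^{iI_k\cdot\varphi/h}$, an orthonormal basis of Floquet periodic functions on $\T^n$. We quantize symbols by $\Op(c)e_k=c(\varphi,I_k)e_k$, so that composition is given by
$$
c\,\#\,c'\sim\sum_\nu\frac{h^{|\nu|}}{\nu!}\,\partial_I^\nu c\,D_\varphi^\nu c' .
$$

We use the following standard fact; see~\cite{CdV} and part II of~\cite{Po}. There is an $h$-Fourier integral operator $U$ of order zero associated to $\kappa$, acting from these Floquet periodic functions to $L^2(M)$ and microlocally unitary near $\T^n\times E$. Moreover, $U^*PU$ is there a classical pseudodifferential operator with principal symbol $p\circ\kappa$ and vanishing subprincipal symbol. Egorov's theorem holds for $U$, also in the classes $S_{1/10}$ of symbols losing $h^{-1/10}$ per derivative~\cite{Zw}.

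The functions $u_k=Ue_k$, $k\in\cI(4)$, are orthonormal modulo $\cO(h^\infty)$. After a change of that size we may assume that they are exactly orthonormal. From now on we regard $U$ as an isometry $\ell^2(\cI(4))\to L^2(M)$. It does not depend on $a$.

A matrix has {\em width} $L$ if its entries vanish for $|k-k'|>L$. Let $A(z)$ be the matrix of width $L$, indexed by $\cI(4)$, with
$$
A_{k'k}(z)=(\cP(z)u_k|u_{k'}),\qquad |k-k'|\leq L .
$$
We first compare $\cP$ with $A$, and here the precise size of the error matters. Write $a=a_{\leq\mu}+a_{>\mu}$, according as $\lambda_j\leq\mu$ or $\lambda_j>\mu$ in the eigenfunction expansion of $a$.

\begin{lemma}\label{local}
There is a function $\rho(h)=\cO(h^\infty)$, independent of $a$ and satisfying $\rho(h)\geq2^{-J}$, such that for $a$ in a bounded subset of $L^2$, $z\in\Omega$ and $k\in\cI(3)$,
$$
\|\cP u_k-UAe_k\|+\|\cP^*u_k-UA^*e_k\|\leq Ct(h),\qquad t(h):=\rho(h)+\|a_{>\mu}\|_\infty .
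$$
\end{lemma}

\begin{proof}
Let $\Pi_k$ be the orthogonal projection onto the span of the $u_{k'}$ with $|k'-k|\leq L$. The two vectors to be estimated are $(1-\Pi_k)\cP u_k$ and $(1-\Pi_k)\cP^*u_k$.

Choose $\chi_1,\chi_2\in C_0^\infty(\{|I|<1\})$ with $\chi_1(0)=1$ and $\chi_2=1$ near the support of $\chi_1$. Put
$$
X_i=U\diag\bigl(\chi_i((I_{k'}-I_k)/hL)\bigr)U^*,\qquad i=1,2 .
$$
Then $X_1u_k=u_k$ and $(1-\Pi_k)X_2=0$. Since $hL=h^{1/10}$, Egorov's theorem shows that modulo $\cO(h^\infty)$ the $X_i$ are compactly microlocalized pseudodifferential operators of class $S_{1/10}$, uniformly in $k$. The symbols of $X_1$ and $1-X_2$ have disjoint supports. Hence $(1-X_2)PX_1=\cO(h^\infty)$.

Now let $f=f_{\leq\mu}$ with $\|f\|_{L^2}\leq1$, so that $\partial^\nu f=\cO(\mu^{|\nu|+n})$ uniformly in $f$. In local coordinates, the symbols of $1-X_2$, $f$ and $X_1$ lose at most $h^{-4/5}$ per $x$-derivative and $h^{-1/10}$ per $\xi$-derivative. As $\frac45+\frac1{10}<1$, the composition formula is an asymptotic expansion, gaining $h^{1/10}$ at each order. All its terms vanish, so $(1-X_2)fX_1=\cO(h^\infty)$, uniformly in $f$ and $k$.

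Let $\rho(h)$ be the largest of $2^{-J}$ and of the norms $\|(1-\Pi_k)Pu_k\|$, $\|(1-\Pi_k)fu_k\|$, over all such $k$ and $f$. The contribution of $a_{>\mu}$ is bounded by its supremum norm.
\end{proof}

The normal form itself is needed only to a fixed order. Let $P^{(N_1)}$ be the series (\ref{qbnf}) truncated after the term in $h^{N_1}$, and put
$$
Z_k(z)=P^{(N_1)}(I_k,\eps b(z)/h;h)-z,\qquad Z(z)=\diag(Z_k(z)).
$$
Then $Z_k'=-1+\cO(h)$, so $Z_k$ has a unique zero $z_k$ in $\Omega$, and $|Z_k(z)|\geq|z-z_k|/2$. Let $\one_r$ be the projection onto $\ell^2(\cI(r))$.

\begin{prop}\label{nf}
For every $N_1$ there is $s_1=s_1(n,N_0,\delta,N_1)$ such that the following holds, uniformly for $a$ in a bounded subset of $C^{s_1}$. The matrix $A(z)$ is bounded, and there are bounded matrices $W(z)$, $W'(z)$ of width $L$, holomorphic in $z\in\Omega$, such that
\begin{equation}\label{conj}
\one_3(W'AW-Z)\one_3,\quad \one_3(W'W-1)\one_3,\quad \one_3(WW'-1)\one_3
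\end{equation}
are all $\cO(h^{N_1})$ in norm.
\end{prop}

\begin{proof}
Assume first that $a$ is smooth. Write $f\equiv f'$ if $f-f'$ vanishes to infinite order on $\T^n\times E$. This relation is preserved by multiplication and differentiation.

For every smooth $f$ we can solve $\omega(I)\cdot\partial_\varphi v\equiv f-\langle f\rangle$. Indeed, take $\chi\in C_0^\infty((-\frac12,\frac12))$ equal to $1$ near $0$, and define the Fourier coefficients of $v$ by
$$
\widehat v(m,I)=\frac{1-\chi(C_0|m|^{N_0}\omega(I)\cdot m)}{i\,\omega(I)\cdot m}\,\widehat f(m,I),\qquad m\neq0 .
$$
The series for $v$ and for the error converge in $C^\infty$. By (\ref{dio}), each term of the error vanishes near $\T^n\times E$.

By Egorov's theorem and (\ref{flat}), $U^*(P+ih\zeta a)U$ has a classical symbol
$$
\widetilde p\sim\sum h^j\widetilde p_j,\qquad \widetilde p_0\equiv p_\infty(I),\qquad \widetilde p_1\equiv i\zeta\,a\circ\kappa .
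$$
We look for $w\sim e^{\zeta g}(1+hv_1+h^2v_2+\ldots)$ and $d\sim p_\infty+\sum_{j\geq1}h^jd_j(I,\zeta)$ such that $\widetilde p\,\#\,w\equiv wd$ at each order in $h$. At order $h$ it suffices to take
$$
\omega\cdot\partial_\varphi g\equiv a\circ\kappa-\langle a\rangle,\qquad d_1=i\zeta\langle a\rangle .
$$
At order $h^{j+1}$, after division by $e^{\zeta g}$, the equation reads
$$
-i\omega\cdot\partial_\varphi v_j+f_j\equiv d_{j+1},
$$
where $f_j$ is a polynomial in $\zeta$ determined by the previous steps. We take $d_{j+1}=\langle f_j\rangle$ and solve for $v_j$. This defines the series (\ref{qbnf}).

Truncate $w$ and $d$ at order $N_1$. Since $e^{\zeta g}\neq0$, there is a finite sum $w'=e^{-\zeta g}(1+hv_1'+\ldots)$, holomorphic in $\zeta$, such that $w'\#w$ and $w\#w'$ equal $1+\cO(h^{N_1+1})$. A symbol $\equiv0$ is $\cO(h^\infty)$, with all its derivatives, where $\dist(I,E)\leq4h^\delta$. Also $\Op(wd)=\Op(w)\Op(d)$. This gives (\ref{conj}) with the matrices of $\Op(w')$, $\Op(\widetilde p)-z$, $\Op(w)$ in place of $W'$, $A$, $W$.

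The entries of these three matrices are $\cO(\langle k-k'\rangle^{-\infty})$. By the Schur test they are bounded, and truncation to width $L$ changes them by $\cO(h^\infty)$. Let $W$ and $W'$ be the truncations of $\Op(w)$ and $\Op(w')$. The truncation of $\Op(\widetilde p)-z$ is $A+\cO(h^\infty)$. This proves (\ref{conj}).

Only errors $\cO(h^{N_1})$ are required. The argument therefore uses finitely many derivatives of $a$, their number depending only on $n,N_0,\delta,N_1$, and it extends to $a\in C^{s_1}$ by approximation.
\end{proof}

\section{The resolvent near the tori}

We begin with the identity responsible for the quadratic error. Let $z\notin\Sigma$ and $u,u'\in H^2(M)$, and suppose that
$$
\cP u=f+r,\qquad \cP^*u'=f'+r'.
$$
Then $Rf=u-Rr$ and $(Rr|f')=(r|u')-(Rr|r')$. Hence
\begin{equation}\label{two}
(Rf|f')=(u|f')-(r|u')+(Rr|r').
\end{equation}

\begin{prop}\label{loc}
Let $a$ be as in Proposition {\rm\ref{nf}}, and let $h^{N_1/3}\leq\gamma\leq1$. Let $z\in\Omega\setminus\Sigma$ satisfy $|z-z_k|\geq\gamma$ for all $k\in\cI(4)$. Then for small $h$,
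$$
\bigl\|\one_1\bigl(W'U^*R(z)UW-Z^{-1}\bigr)\one_1\bigr\|\leq\frac C{\gamma^2}\Bigl(h^{N_1}+h^{-n}t(h)+h^{-n}t(h)^2\|R(z)\|\Bigr).
$$
\end{prop}

\begin{proof}
The matrix $\cE=WZ^{-1}W'$ has width $2L$ and norm $\cO(1/\gamma)$. In a product of a bounded number of matrices of width $L$, applied to a vector supported in $\cI(2)$, we may insert $\one_3$ between the factors, by (\ref{room}). Between two projections $\one_2$, and modulo $\cO(h^{N_1}/\gamma)$, we therefore get from (\ref{conj})
$$
A\cE=W(W'AW)Z^{-1}W'=WW'=1,\qquad \cE A=WZ^{-1}(W'AW)W'=WW'=1 .
$$
Thus $Q=\one_2(1-A\cE)\one_2$ has width $3L$, and $\|Q\|\leq Ch^{N_1}/\gamma\leq1/2$.

Let $g,g'$ be unit vectors supported in $\cI(1)$, and put $f=Wg$, $f'=W'^*g'$. For $j\leq J$ the vector $Q^jf$ is supported within a distance $(3J+1)L$ of $\cI(1)$. By (\ref{room}) it never comes near the boundary of $\cI(2)$, so $A\cE Q^jf=Q^jf-Q^{j+1}f$. Consequently $x=\cE\sum_{j<J}Q^jf$ is supported in $\cI(2)$, and
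$$
Ax=f-Q^Jf,\qquad \|x\|\leq C/\gamma,\qquad \|x-\cE f\|\leq Ch^{N_1}/\gamma^2 .
$$
Since $\|x\|_{\ell^1}\leq Ch^{-n/2}\|x\|$ and $2^{-J}\leq t(h)$, Lemma \ref{local} gives
$$
\cP Ux=Uf+r,\qquad \|r\|\leq Ch^{-n/2}t(h)/\gamma .
$$
The same construction with $A^*$ and $\cE^*$ produces $x'$ such that $\cP^*Ux'=Uf'+r'$, with the same bounds for $x'$ and $r'$. By (\ref{two}),
$$
(RUf|Uf')=(\cE f|f')+\gamma^{-2}\cO\bigl(h^{N_1}+h^{-n}t(h)+h^{-n}t(h)^2\|R\|\bigr).
$$
Finally, $(\cE f|f')=(W'WZ^{-1}W'Wg|g')=(Z^{-1}g|g')+\cO(h^{N_1}/\gamma)$.
\end{proof}

\section{Asymptotic expansion of eigenvalues}

We first show that a formula like that of Proposition \ref{loc} produces eigenvalues with the right multiplicities. No separation between the $z_k$ is needed.

\begin{prop}\label{match}
Let $N\geq1$ and $\gamma=h^{N+n+1}$, and let $a$ be as in Proposition {\rm\ref{weg}}. Let $\cJ\subset\cJ'$ be sets of $\cO(h^{-n})$ indices. For $k\in\cJ'$, let $Z_k$ be holomorphic in $\Omega$, with $Z_k'=-1+\cO(h)$ and with a zero $z_k$ in a fixed compact subset of $\Omega$. Let $X(z):\ell^2(\cJ)\to L^2(M)$ and $Y(z):L^2(M)\to\ell^2(\cJ)$ be holomorphic in $\Omega$. Assume that
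\begin{equation}\label{hyp}
\bigl\|Y(z)R(z)X(z)-\diag(1/Z_k(z))_{k\in\cJ}\bigr\|\leq1
\end{equation}
whenever $z\in\Omega$ is at a distance $\geq\gamma$ from $\Sigma\cup\partial\Omega\cup\{z_k;\ k\in\cJ'\}$. Then for small $h$ there is an injective map $k\mapsto z(k)$ from $\cJ$ into the list of eigenvalues, with $|z(k)-z_k|\leq h^N/\sqrt2$.
\end{prop}

\begin{proof}
Consider a grid of squares of side $h^N/2$. There are $\cO(h^{-n})$ points $z_k$ and eigenvalues in a neighborhood of $\overline\Omega$, and $h^{-n}\gamma\ll h^N$. We can therefore translate the grid so that its lines stay at a distance $\geq\gamma$ from all of them. Let $\Gamma$ be a square containing $m\geq1$ of the points $z_k$, $k\in\cJ$. By (\ref{hyp}),
$$
\frac1{2\pi i}\int_{\partial\Gamma}YRX\,dz=\diag\Bigl(\frac{1_\Gamma(z_k)}{Z_k'(z_k)}\Bigr)+\cO(h^N),
$$
so the left hand side has rank at least $m$.

Now let $z_0\in\Gamma$ be an eigenvalue. Near $z_0$ the matrix ${\cal M}$ in (\ref{F}) has a Smith form $M_1(z)\diag((z-z_0)^{m_i})M_2(z)$, where $M_1,M_2$ are holomorphic and invertible and $\sum m_i$ is the multiplicity of $z_0$. Up to a holomorphic term, $YRX$ is thus a sum of terms $(z-z_0)^{-m_i}x_i(z)\otimes y_i(z)$, with $x_i$, $y_i$ holomorphic. By Leibniz' formula the residue of such a term has rank at most $m_i$. Hence $\Gamma$ contains at least $m$ eigenvalues. We define the injection square by square.
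\end{proof}

\noindent{\em Proof of Theorems {\rm\ref{main}} and {\rm\ref{prev}}.} For Theorem \ref{main}, define $s_*$ by
\begin{equation}\label{sstar}
\mu^{-s_*(\mu)}=\rho(h)+\|(a_0)_{>\mu}\|_\infty,\qquad h=\mu^{-5/4}.
\end{equation}
The right hand side is $\cO(\mu^{-\infty})$, so $s_*\to\infty$. In Theorem \ref{prev} we have instead $\|(a_0)_{>\mu}\|_\infty\leq C\mu^{n-\ell}$, and the functions (\ref{rand}) form a bounded subset of $C^\ell$. In both cases the random part of $a_{>\mu}$ is bounded, for large $\mu$, by
$$
C\sum_{\lambda_j>\mu}\lambda_j^{n/2-s(\mu)}\leq C\mu^{2n-s(\mu)}.
$$
Hence $t(h)\leq C\mu^{3n-s(\mu)}$ for small $h$. Since $\widetilde\mu=\mu^{3/2}\leq\mu^2$, (\ref{sig}) gives $\sigma_*\geq c_0\mu^{-\frac32(s(\mu)+1)}$. We arrive at the decisive inequality
\begin{equation}\label{win}
t(h)+\frac{t(h)^2}{\sigma_*}\leq C\mu^{6n+2-s(\mu)/2}.
\end{equation}

We may assume that $N\geq2$. Put $\gamma=h^{N+n+1}$ and $N_1=3(N+n+1)$. Suppose that (\ref{res}) holds. This has probability at least $1-h^N$ in case (S). In case (W) it is almost surely true for all small $h$, by Lemma \ref{as}, and the exceptional set does not depend on $N$ or on the charts.

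Take $\cJ=\cI(1)$, $\cJ'=\cI(4)$, $X=UW\one_1$ and $Y=\one_1W'U^*$. At the points $z$ considered in Proposition \ref{match} we have $\|R(z)\|\leq h^{-C_2}/\sigma_*$, where $C_2$ depends only on $n,N,K$, with $K=1$ in case (W). By Proposition \ref{loc} and (\ref{win}), the left hand side of (\ref{hyp}) is at most
$$
C\gamma+Ch^{-C_3}\mu^{-s(\mu)/2},\qquad C_3=C_3(n,N,K).
$$
This tends to $0$ if $s(\lambda)\to\infty$. It also does so if $s=\ell+2n$ with $\ell$ large enough, and we then require in addition that $\ell\geq s_0,s_1$. Proposition \ref{match} applies. Changing the order of truncation in (\ref{zk}) from $N_1$ to any order $\geq N$ moves $z_k$ by $\cO(h^{N+1})$, so $({\rm BS}_N)$ follows.

In Theorem \ref{prev}, the law of $a-a_0$ is a compactly supported probability measure on $C^\ell$ which does not depend on $a_0$. This gives the prevalence.\hfill$\Box$

\section{The analytic case with large $\eps$}

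We now prove Theorem \ref{anal}. The conjugating operators will be exponentially large, so the equation must be solved near $\Lambda$ with an exponentially small error. Put
$$
\te=h^\delta,\qquad \sigma=e^{-\te^{3/2}/h},\qquad \cJ=\cI(1),\qquad \cJ'=\cI(2).
$$
Then $\eps,h\leq\te^2$ and $\sigma_*=\sigma$. We take $\Omega\ni E_0$, $\gamma=h^{N+n+1}$, and a large integer $N_1$.

Write the Riemannian volume as $v(\varphi)\,d\varphi$. Multiplication by $v^{1/2}e^{-iS/h}$ maps $L^2(M)$ unitarily onto $L^2(d\varphi)$, where we use the basis $e_k=(2\pi)^{-n/2}e^{ik\cdot\varphi}$. With $\widehat\eta=hD_\varphi-I_0$, it transforms $P+i\eps a_0$ into
$$
A=E_0+\omega\cdot\widehat\eta+\sum\widehat\eta_i\,g^{ij}(\varphi)\,\widehat\eta_j+h^2V_1(\varphi)+i\eps a_0(\varphi),
$$
with $V_1$ analytic. We identify a differential operator $X=\sum X_\nu(\varphi)\widehat\eta^\nu$ with its symbol $\sum X_\nu(\varphi)\eta^\nu$. We write $X\#Y$ for the symbol of a composition and $X\cdot Y$ for the pointwise product.

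{\em The normal form.} Consider polynomials in $(\eta,\eps,h)$ with coefficients analytic in $\varphi$. Give $\eta$ the weight $1$, and $\eps$ and $h$ the weight $2$. If $X$ and $Y$ have weights $j$ and $l$, then all terms of $h^{-1}[X,Y]$ have weight $\geq j+l-1$. Let $G=G_2+\ldots+G_{N_1}$, with $G_j$ of weight $j$, and put
$$
T=iG/h,\qquad \ad X=[X,T].
$$
For $2\leq j\leq N_1$, the part of weight $j$ in $\sum_l\ad^lA/l!$ is $\omega\cdot\partial_\varphi G_j$ plus an expression depending only on $A$ and $G_2,\ldots,G_{j-1}$. Since $\omega$ is Diophantine, we can choose the $G_j$ successively, analytic in $\varphi$, so that all terms of weight $\leq N_1$ are independent of $\varphi$. Their sum $d=d(\eta,\eps,h)$ is the truncation of the series in the introduction. Put $z_k=d(\eta_k,\eps,h)$.

{\em Analytic norms.} Let
$$
\|X\|_r=\sum_{\nu,m}|\widehat X_\nu(m)|\,(2\te)^{|\nu|}e^{r|m|}.
$$
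For some $r_0>0$ we have $\|A\|_{r_0}\leq C$ and $\|G\|_{r_0}\leq C\te^2$. The composition formula is
$$
X\#Y=\sum_mX(\varphi,\eta+hm)\widehat Y(m,\eta)e^{im\cdot\varphi}.
$$
If $X$ has degree $\leq q$ in $\eta$, then $\|X(\cdot,\cdot+hm)-X\|_r\leq(e^{hq|m|/\te}-1)\|X\|_r$. Hence for every $\theta>0$,
\begin{align}
\|X\#Y\|_r&\leq\|X\|_r\|Y\|_{r+hq/\te},\label{prod}\\
\|X\#Y-X\cdot Y\|_r&\leq\frac{hq}{\te\,\theta}\|X\|_r\|Y\|_{r+\theta+hq/\te}.\label{comm}
\end{align}
Since $X^*=\sum\eta^\nu\#\overline{X_\nu}$, we also have $\|X^*\|_r\leq\|X\|_{r+hq/\te}$.

Let $q_0$ bound the degrees of $A$ and $G$. In this section we take $J=[c\te/h]$, where $2q_0c=r_0/100$. All the operators below have degree $q\leq2q_0J$, so that $hq/\te\leq r_0/100$. By (\ref{prod}), writing $T^j=T^{j-1}\#T$,
$$
\|T^j\|_{r_0/2}\leq(C\te^2/h)^j\leq(C'\te J)^j,\qquad j\leq J .
$$
Next let $1\leq l\leq J$, let $X$ have degree $\leq q_0l$, and let $r\leq3r_0/4$. Apply (\ref{comm}) to $X\#G$ with $\theta=r_0/8$, and to $G\#X$ with $\theta=r_0/(8l)$. Since $hq_0/\te\leq r_0/(8l)$, this gives
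$$
\|\ad X\|_r\leq Cl\te\,\|X\|_{r+r_0/(4l)}.
$$
Iterating $l$ times, we obtain $\|\ad^lA\|_{r_0/2}/l!\leq C(C\te)^l$.

Now define the differential operators
$$
W=\sum_{j<J}\frac{T^j}{j!},\qquad W'=\sum_{j<J}\frac{(-T)^j}{j!},\qquad \widehat A=\sum_{l<J}\frac{\ad^lA}{l!}.
$$
The binomial formula gives
$$
W\widehat A-AW={\sum}'\,\frac{T^j}{j!}\frac{\ad^lA}{l!},\qquad \widehat AW'-W'A={\sum}'\,\frac{\ad^lA}{l!}\frac{(-T)^j}{j!},
$$
and $W'W-1=\sum'(-T)^jT^l/(j!\,l!)$, where $\sum'$ runs over $j,l<J$ with $j+l\geq J$. Each of these three sums has norm at most $Ce^{2J}(C\te)^J$ in $\|\cdot\|_{r_0/3}$. Put $r=r_0/4$. For small $h$ we conclude that
\begin{equation}\label{bounds}
\begin{gathered}
\|W\widehat A-AW\|_r+\|\widehat AW'-W'A\|_r+\|W'W-1\|_r\leq e^{-J},\\
\|W\|_r+\|W'\|_r\leq e^{C\te^2/h},\qquad \|\widehat A-d\|_r\leq C\te^{N_1+1},
\end{gathered}
\end{equation}
and that the adjoints satisfy the same bounds. In the last estimate, the terms with $l\leq N_1$ are handled by the choice of $G$, and the others by the bound on $\ad^lA$.

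The matrix of $X$ is $X_{k'k}=\widehat X(k'-k,\eta_k)$. As $|\eta_k|\leq2\te+h\dist(k,\cJ')$, all our operators satisfy
\begin{equation}\label{column}
\sum_{k'}e^{r|k'-k|}|X_{k'k}|\leq\|X\|_r\,e^{r\dist(k,\cJ')/10}.
\end{equation}

{\em Solving near the torus.} Choose $N_1$ so that $\te^{N_1}\leq h^{n}\gamma^2$. Let $z\in\Omega\setminus\Sigma$ be at a distance $\geq\gamma$ from the $z_j$, $j\in\cJ'$, and let $k\in\cJ$. Consider the compression of $\widehat A-z$ to $\cJ'$, on the space with the norm $\sum_je^{r|j-k|}|x_j|$. By (\ref{bounds}) and (\ref{column}) it differs from $\diag(z_j-z)$ by $\cO(\te^{N_1+1})$, so it can be inverted by a Neumann series. We obtain $x$, supported in $\cJ'$, with
$$
(\widehat A-z)x=e_k+y,\qquad \Bigl\|x-\frac{e_k}{z_k-z}\Bigr\|_{\ell^1}\leq\frac{C\te^{N_1+1}}{\gamma^2}.
$$
Here $y$ is the part of $(\widehat A-d)x$ outside $\cJ'$, and $\sum_je^{r|j-k|}|y_j|\leq1$. On the support of $y$ we have $|j-k|\geq\te/h$. Hence (\ref{column}) gives
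$$
\|Wy\|\leq e^{C\te^2/h-r\te/(2h)}.
$$

The operator $\cP(z)$ is $A-z+i\eps(a-a_0)$, and $\|a-a_0\|_\infty\leq h^{-C}\sigma$. Since $\te\gg\te^{3/2}\gg\te^2\gg h\log(1/h)$, the vector $u=Wx$ satisfies
$$
\cP u=We_k+r_1,\qquad \|u\|\leq e^{C\te^2/h},\qquad \|r_1\|\leq\sigma e^{C\te^2/h}.
$$
For $k'\in\cJ$, the same argument applied to the adjoints gives $u'$ such that $\cP^*u'=W'^*e_{k'}+r_1'$, with the same bounds. By (\ref{two}) and (\ref{bounds}),
$$
(RWe_k|W'^*e_{k'})=x_{k'}+\cO\bigl(e^{C\te^2/h}(\sigma+\sigma^2\|R(z)\|)\bigr).
$$

With probability at least $1-h^N$ we have (\ref{res}), so that $\|R(z)\|\leq h^{-C}/\sigma$ at the points considered in Proposition \ref{match}. The remainder is then $\cO(h^\infty)$. Thus the entries of $W'RW$ indexed by $\cJ$ differ from those of $\diag(1/(z_k-z))$ by $\cO(h^n\te)$. This gives (\ref{hyp}), with $Z_k(z)=z_k-z$ and with $X$, $Y^*$ the restrictions of $W$, $W'^*$ to $\ell^2(\cJ)$. The terms omitted from $d$ contribute $\cO(\te^{N_1+1})=\cO(h^{N+1})$ to $z_k$, and Theorem \ref{anal} follows from Proposition \ref{match}.\hfill$\Box$

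\section{KAM tori and the completely integrable case}

The cubes of side $h$ centered at the points $I_k$, $k\in\cI(1)$, cover $E$ and lie in a neighborhood shrinking to $E$. As $E$ is compact,
\begin{equation}\label{count}
\#\cI(1)=(2\pi h)^{-n}\bigl(\vol{\cal T}+o(1)\bigr),\qquad {\cal T}=\kappa(\T^n\times E).
\end{equation}
Consider case (W), and put ${\cal A}=\{1<|\xi|<2\}\subset T^*M$. By the Weyl law for the real parts of the eigenfrequencies~\cite{Sj00}, the number of those with $1\leq h\Re\tau\leq2$ is $(2\pi h)^{-n}(\vol{\cal A}+o(1))$. If ${\cal T}\subset{\cal A}$, the numbers (\ref{tauk}) lie in this strip for small $h$. Theorem \ref{main} and (\ref{count}) therefore give the following result, whatever the geodesic flow does outside ${\cal T}$.

\begin{prop}\label{share}
Let ${\cal T}\subset{\cal A}$, and let $a$ be as in Theorem {\rm\ref{main}}. Almost surely, the quasi-eigenfrequencies {\rm(\ref{tauk})} describe, modulo $\cO(h^\infty)$, a proportion $\vol{\cal T}/\vol{\cal A}+o(1)$ of the eigenfrequencies with $1\leq h\Re\tau\leq2$.
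\end{prop}

For a small perturbation of a non-degenerate completely integrable metric, the KAM theorem~\cite{Pos,La,Po} allows us to take this proportion close to $1$.

\medskip
\noindent{\em Proof of Theorem {\rm\ref{integ}}.} Let $j\geq1$. Up to a set of arbitrarily small volume, we can cover ${\cal A}$ by finitely many disjoint action-angle charts over balls, contained in ${\cal A}$. We take the action integrals as coordinates $I$, so that the charts are exact. In each of them (\ref{flat}) holds identically. Let $E$ be the set of actions in a slightly smaller closed ball that satisfy (\ref{dio}). It is compact, and by hypothesis it has almost full measure in that ball when $C_0$ is large. We obtain a system of charts with $\vol{\cal T}\geq(1-1/j)\vol{\cal A}$.

Let $s_*^{(j)}$ be the function (\ref{sstar}) for this system. Choose $s_*\to\infty$ such that for each $j$ we have $s_*(\lambda)\leq s_*^{(j)}(\lambda)$ for large $\lambda$. If $s\leq s_*$ for large $\lambda$, then almost surely Proposition \ref{share} holds for all $j$ at once. It remains to take $j>1/\theta$.\hfill$\Box$

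\end{document}
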